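# A Complete Set of Higher Spin Currents in the $\mathcal N=1$ Stringy Coset Minimal Model for All $N$ and $k$

Claude

*Autonomous unpublished manuscript*

## Abstract

Ahn constructed sixteen currents of the $\mathcal N=1$ coset model based on $SU(3)$ at level $(3,k)$. The evidence that these suffice comes from character counting. The existing finiteness theorem for such cosets applies only at generic level, so it does not cover the unitary series.

This paper treats the $SU(N)$ model for every $N$ and every positive integer $k$. One closed formula gives the currents of all spins, and finitely many of them are proved to form a complete set. More strongly, the algebra is $C_2$-cofinite and its bosonic part is rational. Finiteness and rationality are also proved for the diagonal $SU(N)$ cosets at arbitrary positive integer levels $(k,l)$. The proof embeds the coset in free fermions and shows that a non-composite current of very large spin would contradict the finiteness of the Jones index.

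## 1 Introduction

Minimal model holography [2] relates higher spin gravity on $AdS_3$ to the cosets

$$
\frac{\widehat{SU}(N)_k\oplus\widehat{SU}(N)_l}{\widehat{SU}(N)_{k+l}}
\tag{1.1}
$$

with $l=1$. In that case the chiral algebra is a $W_N$ minimal model [6], which is rational [7]. For larger $l$ there are many more currents. At $l=N$ the second factor can be extended to $N^2-1$ adjoint fermions, and the coset becomes supersymmetric. Let $\mathcal W_{N,k}$ denote its chiral algebra. It consists of all fields built from the fermions and the level $k$ currents that commute with the diagonal currents, with null fields set to zero.

For $N=3$, Ahn, Schoutens and Sevrin [3] inferred from the vacuum character that there are eight supercurrents, with spins up to $\frac{13}{2}$. Ahn [1] constructed them and computed three of their superfusion rules. He proposed general $N$ and general $(k,l)$ as further problems, and later reached spin $\frac92$ for general $N$ [4]. None of these works proves that the list of currents ends. Creutzig and Linshaw [5] proved that it does for generic $k$, that is, outside an unspecified countable set. This gives no conclusion at a given integer level.

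Call a set of currents *complete* if their derivatives and normal ordered products span the algebra. The operator product expansions (OPEs) of a complete set close. The main result is the following.

**Theorem.** *Let $N\ge2$ and $k\ge1$ be integers.*

*(a) The spin-$s$ currents of $\mathcal W_{N,k}$ are spanned by the explicit currents $O_w$ of (3.2), where $w$ runs over the spin-$s$ products of traces of the fermions.*

*(b) There is a finite $s_0(N,k)$ such that every current of spin greater than $s_0$ is a sum of normal ordered products $(\partial A\,B)$ with $A,B\in\mathcal W_{N,k}$. That is, $\mathcal W_{N,k}$ is $C_2$-cofinite. In particular, the $O_w$ of spin at most $s_0$ form a finite complete set.*

*(c) The bosonic part of $\mathcal W_{N,k}$ is $C_2$-cofinite and rational, and its modules form a modular tensor category. The same holds for the coset (1.1) for all integers $k,l\ge1$.*

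*(d) A terminating procedure finds a complete set for $\mathcal W_{N,k}$ and certifies that it is complete.*

Part (a) is elementary. Parts (b) and (c) settle the coset rationality problem for the diagonal cosets (1.1). To my knowledge they were known only in special families, such as one level equal to $1$, or the super Virasoro series at $N=2$.

Xu [8] proved that these cosets have finite index in the operator algebraic formulation, and his theorem is an input here. It does not by itself bound the spins of generating fields. McRae [9] reduced coset rationality to $C_2$-cofiniteness, and Dong, Ren, Xu and Zhu [10] proved that the two properties are equivalent for unitary algebras. Riesen [11] proved $C_2$-cofiniteness for orbifolds by finite groups. The criterion of [12] requires the stress tensor to be a positive combination of stress tensors of regular subalgebras, whereas $\mathcal W_{N,k}$ has only one spin-2 current. For certain cosets, $C_2$-cofiniteness is still taken as a hypothesis in [13].

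The proof of (b) considers a state of large weight $h$ orthogonal to all products $(\partial A\,B)$, the same starting point as in [10]. In a free fermion realization, this state turns out to be a gas of positive density at the length scale $h^{-1/2}$. Orthogonality implies that no operator localized at this scale can lower its energy while remaining in the subalgebra. Finite index provides such an operator. The strategy was suggested by the uniqueness theorems for thermal and ground states in [14].

Section 2 proves a finiteness result for all finite index subalgebras of free fermions. Section 3 constructs the coset currents and proves the Theorem. Section 4 discusses what remains open. The Appendices prove two estimates.

## 2 The higher spin currents in the free fermion model

### 2.1 The free fermion algebra: review

Let $\mathcal F$ be the Neveu–Schwarz vacuum module of $n$ real fermions, with vacuum $\Omega$ and Hilbert completion $H$. States are identified with currents, so weight and spin mean the same thing. For $r,s\in\mathbb Z+\frac12$,

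$$
\{\psi^a_r,\psi^b_s\}=\delta^{ab}\delta_{r+s,0},\qquad (\psi^a_r)^*=\psi^a_{-r},\qquad \psi^a_r\Omega=0\quad(r>0),
$$

$$
L_m=\tfrac12\sum_{a,r}r:\!\psi^a_{m-r}\psi^a_r\!:\,,\qquad [L_m,\psi^a_r]=-(r+\tfrac m2)\psi^a_{r+m}.
\tag{2.1}
$$

Put $e_r(\theta)=e^{ir\theta}$, and take norms of functions in $L^2((-\pi,\pi),d\theta/2\pi)$. For $f=\sum f_re_r$, the operator $\psi^a(f)=\sum f_r\psi^a_r$ has norm at most $\|f\|$.

Fix $I=(-\frac\pi2,\frac\pi2)$. Let $\mathcal P(I)$ be the algebra of polynomials in the $\psi^a(f)$ with $f$ supported in $I$, and let $\mathcal M(I)$ be its weak closure.

For $0<\ell\le1$, define the Möbius map $\delta_\ell$ by $\tan\frac{\delta_\ell(\theta)}2=\ell\tan\frac\theta2$. It is implemented by a unitary $U_\ell$ generated by $L_1-L_{-1}$:

$$
U_\ell\,\psi^a(f)\,U_\ell^*=\psi^a(D_\ell f),\qquad D_\ell^{-1}f=(\delta_\ell')^{1/2}\,f\circ\delta_\ell .
\tag{2.2}
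$$

The unitary $D_\ell$ preserves the spaces of positive and negative modes.

For periodic $g=\sum g_me^{im\theta}$, write $T(g)=\sum g_mL_m$. If $\phi$ is smooth, real and periodic and $\xi\in\mathcal F$, then

$$
\langle\xi,T(\phi^2)\xi\rangle+\frac n4\|\phi'\|^2\|\xi\|^2=\sum_{a,\,r>0}r\,\|\psi^a(\phi e_r)\xi\|^2\ \ge 0 .
\tag{2.3}
$$

This is a form of the quantum energy inequality [15]. To derive it, normal order $\psi^a(\phi e_{-r})\psi^a(\phi e_r)$. The normal ordered terms sum to $\sum\phi_i\phi_jL_{i+j}$, because $\sum_s:\!\psi^a_{m-s}\psi^a_s\!:\,=0$. For each $a$, the contractions give

$$
\sum_{r>0}r\,\|(\phi e_r)_-\|^2=\sum_{m>0}\frac{m^2}2|\phi_m|^2=\frac14\|\phi'\|^2,
\tag{2.4}
$$

where the subscript $-$ denotes the part with negative modes.

### 2.2 Complete sets and finite index: review

For a vertex superalgebra $\mathcal A$, let $C_2(\mathcal A)$ be the span of the products $(\partial A\,B)=A_{(-2)}B$. It contains $A_{(-j)}B$ for all $j\ge2$. The algebra is *$C_2$-cofinite* if this subspace has finite codimension. In the positively graded algebras considered here, homogeneous representatives of $\mathcal A/C_2(\mathcal A)$ form a complete set [16].

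Now let $\mathcal A\subset\mathcal F$ be a unitary subalgebra that contains the stress tensor of $\mathcal F$. Write $A_m$ for the mode of $A$ that lowers weight by $m$. If $A\in\mathcal A$ has weight $d$, unitarity gives that $(A_m)^*$ is a sum of modes $A'_{-m}$ with $A'\in\mathcal A$ of weight at most $d$.

Let $e$ be the orthogonal projection onto the closure of $\mathcal A$. It commutes with $L_0$ and $U_\ell$. Say that $\mathcal A$ has *finite index* if there are $b_1,\dots,b_q\in\mathcal M(I)$ such that

$$
\|\xi\|^2\le\sum_{j=1}^q\|e\,b_j\,\xi\|^2\qquad\text{for all }\xi\in H .
\tag{2.5}
$$

The same inequality then holds with $U_\ell b_jU_\ell^*$ in place of $b_j$. Section 3 derives (2.5) from finiteness of the Jones index.

### 2.3 Subalgebras of finite index

**Proposition.** *If $\mathcal A\subset\mathcal F$ has finite index, then $\mathcal A$ is $C_2$-cofinite.*

Suppose that this fails. Then there is a sequence of unit vectors $v\in\mathcal A$, orthogonal to $C_2(\mathcal A)$, with weights $h\to\infty$. Assume $h\ge4$ and put

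$$
\ell=h^{-1/2},\qquad n^a_r=\|\psi^a_rv\|^2\le1\quad(r>0).
$$

All limits $\ell\to0$ are taken along this sequence or a subsequence.

**• The conditions on $v$**

**Lemma 1.** *Let $A\in\mathcal F$ have weight $d$, and let $u\in\mathcal A$ have weight at most $h-d-1$. Then $\langle u,A(z)v\rangle=0$. In particular, $L_mv=0$ for $m\ge3$.*

*Proof.* The complement $\mathcal A^\perp$ is invariant under the modes of $\mathcal A$. If $A\in\mathcal A^\perp$, skew symmetry gives $A(z)v=\pm e^{zL_{-1}}v(-z)A$, whose coefficients lie in $\mathcal A^\perp$.

If $A\in\mathcal A$, only a mode $A_m$ with $m\ge d+1$ contributes. The vector $(A_m)^*u$ is a sum of terms $A'_{(d'-m-1)}u$ with $A'\in\mathcal A$ of weight $d'\le d$. These lie in $C_2(\mathcal A)$ and are orthogonal to $v$.

For the last statement, take $A$ to be the stress tensor and $u=L_mv$. ∎

**• The occupation numbers**

The Virasoro conditions alone confine the fermions to momenta of order $\sqrt h$.

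**Lemma 2.** *There is a constant $C$, depending only on $n$, such that*

$$
\ell\sum_{a,\,r>0}e^{\ell r/20}\,n^a_r\le C .
\tag{2.6}
$$

The proof is in Appendix A.

**• Local operators cannot lower the energy inside $\mathcal A$**

Call a family of test functions $f_\ell$ *local* if the rescaled functions $\ell^{1/2}f_\ell(\ell x)$, extended by zero to $|x|\ge\pi/\ell$, converge in $L^2(\mathbb R)$. A *local operator* is a fixed polynomial in operators $\psi^a(f_\ell)$ with local test functions.

For $b\in\mathcal P(I)$, the operator $U_\ell bU_\ell^*$ is local, because $\delta_\ell(\theta)/\ell\to2\tan\frac\theta2$ smoothly on $\bar I$.

Let $Q$ be the projection onto weights at most $h-1/\ell$.

**Lemma 3.** *Let $X$ be a local operator.*

*(i) For every $\varepsilon>0$ there is a $\Lambda$ such that, for small $\ell$, $\|(1-Q)X\xi\|^2\le\varepsilon\|\xi\|^2$ whenever $\xi$ has weights at most $h-\Lambda/\ell$.*

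*(ii) $\|eQXv\|\to0$ as $\ell\to0$.*

*Proof.* Up to an arbitrarily small error in operator norm, we may take $f_\ell(\theta)=\ell^{-1/2}f(\theta/\ell)$ with $f\in C_c^\infty(\mathbb R)$.

(i) The modes of $f_\ell$ with $|\ell r|>\Lambda'$ have total norm $O(1/\Lambda')$, uniformly in $\ell$. Once they are dropped, a polynomial of degree $d$ raises the weight by at most $d\Lambda'/\ell$. Take $\Lambda'$ large and $\Lambda=d\Lambda'+1$.

(ii) Wick contractions are bounded numbers and $Qv=0$. It therefore suffices to treat a normal ordered monomial of degree $d\ge1$. We have $\psi^a(f_\ell)=\int\frac{dx}{2\pi}f(x)\Psi^a(x)$, where

$$
\Psi^a(x)=\ell^{1/2}\sum_r\psi^a_r\,e^{-i\ell rx}=\ell^{1/2}z^{1/2}\psi^a(z),\qquad z=e^{i\ell x}.
$$

For each $\ell$, choose any unit vector $u$ in the range of $eQ$, and set

$$
\Phi(x_1,\dots,x_d)=\langle u,:\!\Psi^{a_1}(x_1)\cdots\Psi^{a_d}(x_d)\!:v\rangle .
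$$

This is a finite sum of exponentials. It is enough to show that $\Phi\to0$ uniformly on compact subsets of $\mathbb R^d$.

A Taylor coefficient of $\Phi$ of order $m$ at the origin is a sum of terms $\langle u,A(1)v\rangle$, with $A$ of weight at most $m+d/2$. By Lemma 1, it vanishes as soon as $1/\ell\ge m+d/2+1$.

To bound $\Phi$, write $\Psi=\sum_{j\in\mathbb Z}\Psi_j$, where $\Psi_j$ contains the modes with $j\le\ell r<j+1$. Each block has at most $2/\ell$ modes. The vectors $\psi^a_rv$ for different $r$ are orthogonal. Hence, for $|\mathrm{Im}\,x|\le y$, using (2.6) for the second bound,

$$
\|\Psi_j(x)\|\le\sqrt2\,e^{(|j|+1)y},\qquad
\|\Psi_j(x)v\|\le\sqrt C\,e^{(j+1)y-j/40}\quad(j\ge0).
$$

A term $(j_1,\dots,j_d)$ contributes to $\Phi$ only if it can lower the weight, which requires $\sum_i(j_i+1)>0$. With $J=\max_ij_i$, this forces $J\ge0$ and $|j_i|+1\le d(J+1)$ for all $i$. Inside the normal ordering, the factor $\Psi_J$ can be moved next to $v$. Therefore

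$$
|\Phi|\le2^{d/2}\sqrt C\sum_{J\ge0}\big(2d(J+1)\big)^d\,e^{d^2(J+1)y-J/40}.
$$

For $y=1/(80d^2)$ the sum is finite and independent of $\ell$.

Thus the functions $\Phi$ are uniformly bounded on a fixed tube around $\mathbb R^d$, and each Taylor coefficient at the origin is eventually zero. By Montel's theorem and the identity theorem, $\Phi\to0$ locally uniformly. ∎

**• Construction of operators that lower the energy**

The equation $L_0v=hv$ gives $\ell\sum_{a,r}(\ell r)\,n^a_r=1$. Choose $0<p_1<p_2$, independent of $\ell$, such that the ranges $\ell r<p_1$ and $\ell r\ge p_2$ each contribute at most $\frac14$. This is possible by $n^a_r\le1$ and (2.6), respectively.

The window $p_1\le\ell r<p_2$ contains at most $(p_2+1)/\ell$ modes. For some $a$, the mean of $n^a_r$ over it is therefore at least

$$
\kappa=\frac1{2np_2(p_2+1)} .
$$

Cut the window into equal pieces of width $\eta\le\kappa p_1/4$. Along a subsequence, the mean is at least $\kappa$ for one fixed $a$ and one fixed piece $[p,p+\eta)$. Let $R$ be the set of modes with $\ell r$ in that piece.

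Fix an integer $M$, to be chosen later. For $\ell$ so small that $|R|\ge M$, define

$$
c_j=|R|^{-1/2}\sum_{r\in R}e^{-2\pi ijr/|R|}\,\psi^a_r,\qquad j=1,\dots,M .
$$

These satisfy $\{c_i,c_j\}=0$, $\{c_i,c_j^*\}=\delta_{ij}$ and $\|c_jv\|^2\ge\kappa$.

The $c_j$ are local operators. Their rescaled test functions converge pointwise to $\eta^{-1/2}\int_p^{p+\eta}e^{it(x-2\pi j/\eta)}dt$. The limit has the same norm as these functions, so the convergence holds in $L^2$.

For $S\subset\{1,\dots,M\}$, put

$$
E_S=\prod_{j\in S}c_j\prod_{j\notin S}c_jc_j^*,\qquad \xi_S=E_Sv .
$$

The operator $E_S^*E_S$ projects onto the occupation pattern $S$, so $\sum_SE_S^*E_S=1$. Write $\sum'$ for the sum over sets with $|S|\ge\kappa M/2$. The vectors in this sum have three properties.

First, the numbers $\|\xi_S\|^2$ form a probability distribution in which $|S|\le M$ has mean at least $\kappa M$. Hence

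$$
\frac\kappa2\le{\sum}'\|\xi_S\|^2\le1 .
\tag{2.7}
$$

Second, $c_j$ lowers the weight by at least $p/\ell$, while $c_jc_j^*$ raises it by at most $\eta/\ell$. For $|S|\ge\kappa M/2$ it follows that

$$
\xi_S\ \text{ has weights at most }\ h-\frac{\kappa pM}{4\ell}.
\tag{2.8}
$$

Third, let $f$ have only positive modes. Write $f=f^\parallel+f^\perp$, where $f^\parallel$ is the projection onto the test functions of the $c_j$. Then $\psi^a(f^\parallel)E_S=0$, and $\psi^a(f^\perp)$ commutes with $E_S$ up to a sign. So

$$
{\sum}'\|\psi^a(f)\xi_S\|^2\le\|\psi^a(f^\perp)v\|^2\le2\|\psi^a(f)v\|^2+2\|f^\parallel\|^2 .
$$

For the other fermions the same holds with $f^\parallel=0$. Put $\nu_r=2\sum_bn^b_r+2\cdot1_R(r)$. By (2.6), for every fermion index $b$,

$$
{\sum}'\|\psi^b(f)\xi_S\|^2\le\sum_{r>0}\nu_r|f_r|^2,\qquad \ell\sum_{r>0}(1+\ell r)\,\nu_r\le B .
\tag{2.9}
$$

The constant $B$ is independent of both $\ell$ and $M$. This uniformity allows the operators in (2.5) to be replaced by polynomials before $M$ is chosen.

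**Lemma 4.** *Given $b\in\mathcal M(I)$, $B$ and $\varepsilon>0$, there is a $b'\in\mathcal P(I)$ with the following property. For every $\ell\le1$ and every finite family of vectors with $\sum'\|\xi_S\|^2\le1$ that satisfies (2.9),*

$$
{\sum}'\|U_\ell(b-b')U_\ell^*\,\xi_S\|^2\le\varepsilon .
$$

The proof is in Appendix B.

**• Proof of the Proposition**

Make the following choices in order.

1. Set $\varepsilon=\kappa/(24q)$.
2. Choose $b_j'$ by Lemma 4, and put $X_j=U_\ell b_j'U_\ell^*$.
3. Choose one $\Lambda$ that works in Lemma 3(i) for all the $X_j$.
4. Choose $M\ge4\Lambda/(\kappa p)$.

By (2.7) and (2.5),

$$
\begin{aligned}
\frac\kappa2&\le\sum_j{\sum}'\|e\,U_\ell b_jU_\ell^*\,\xi_S\|^2\\
&\le3\sum_j{\sum}'\Big(\|U_\ell(b_j-b_j')U_\ell^*\xi_S\|^2+\|(1-Q)X_j\xi_S\|^2+\|eQX_jE_Sv\|^2\Big).
\end{aligned}
$$

The first term contributes at most $3q\varepsilon$ by Lemma 4. The second contributes at most $3q\varepsilon$ by (2.8) and Lemma 3(i). The third tends to zero by Lemma 3(ii), since the $X_jE_S$ are finitely many local operators. Letting $\ell\to0$ gives $\kappa/2\le\kappa/4$, a contradiction. ∎

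## 3 Higher spin currents in the $\mathcal N=1$ supersymmetric coset minimal model

Let $t^a$ be Hermitian generators of $SU(N)$ with $\mathrm{tr}\,t^at^b=\delta^{ab}$ and $[t^a,t^b]=if^{abc}t^c$. The level $k$ currents obey

$$
[K^a_m,K^b_{m'}]=if^{abc}K^c_{m+m'}+km\,\delta^{ab}\delta_{m+m',0}.
$$

In the algebra $\mathcal F_{\rm ad}$ of adjoint fermions, the currents $J^a=-\frac i2f^{abc}\psi^b\psi^c$ have level $N$. Put $\hat J^a=K^a+J^a$ and $V=\widehat{SU}(N)_k\otimes\mathcal F_{\rm ad}$. Then $\mathcal W_{N,k}$ is the subspace of $V$ annihilated by all $\hat J^a_m$ with $m\ge0$.

**• Construction of the currents**

Define the Casimir operator

$$
\Delta=\tfrac12\hat J^a_0\hat J^a_0+\sum_{m\ge1}\hat J^a_{-m}\hat J^a_m .
\tag{3.1}
$$

Write $\psi=\psi^at^a$. Let $w$ be a product of traces $\mathrm{tr}(\psi_{-r_1}\cdots\psi_{-r_d})$, with all $r_i>0$, applied to the vacuum. If $w$ has weight $s$, define

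$$
\boxed{\,O_w=\prod_{j=1}^{\lfloor(k+2N)s\rfloor}\Big(1-\frac\Delta j\Big)\,w\,}
\tag{3.2}
$$

This uses the standard method of building a projector from a Casimir operator.

*Proof of (a).* The operator $\Delta$ is nonnegative, and its kernel is $\mathcal W_{N,k}$. Under $\hat J$, the space $V$ is a sum of integrable modules whose highest weights $\lambda$ lie in the root lattice. On such a module, $\Delta$ has the eigenvalues $\frac12(\lambda,\lambda+2\rho)+(k+2N)m$ with $m=0,1,\dots$, where $\rho$ is the Weyl vector. These are integers.

The coset energy $L_0-\Delta/(k+2N)$ is nonnegative, so at weight $s$ the eigenvalues are at most $(k+2N)s$. The product in (3.2) is therefore the orthogonal projection $\Pi$ onto $\mathcal W_{N,k}$.

The projection $\Pi$ annihilates $\hat J^a_{-m}V$ for $m\ge0$. Hence $\Pi K^a_{-m}\xi=-\Pi J^a_{-m}\xi$, and induction on the number of $K$'s gives $\Pi V=\Pi\mathcal F_{\rm ad}$. The case $m=0$ shows that only singlets contribute. Singlets are spanned by products of traces [17]. ∎

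As a check, take $x=J^a_{-1}\psi^a_{-1/2}\Omega$, which is proportional to $\mathrm{tr}\,\psi^3$, and $y=K^a_{-1}\psi^a_{-1/2}\Omega$. One finds $\Delta x=3N(x+y)$ and $\Delta y=k(x+y)$. Thus

$$
\Pi x=\frac{k}{k+3N}\Big(x-\frac{3N}k\,y\Big).
$$

Up to normalization, this is the spin-$\frac32$ current $G$ of [1].

**• Embedding in free fermions**

Take $Nk$ complex fermions in $\mathbb C^N\otimes\mathbb C^k$. Their bilinears contain mutually commuting $\widehat{SU}(N)_k$, $\widehat{SU}(k)_N$ and $U(1)$ currents. The three Sugawara tensors add up to the free fermion stress tensor.

By bosonization, these fermions form the lattice algebra of $\mathbb Z^{Nk}$. The $U(1)$ current extends to the algebra of the even sublattice $\mathbb Z\,(2,\dots,2)$, which still commutes with both affine algebras. Let $\mathcal S$ be the tensor product of this lattice algebra with $\widehat{SU}(k)_N$. The latter factor is absent if $k=1$.

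Let $\mathcal F$ consist of these fermions together with the adjoint ones, so that $n=2Nk+N^2-1$. Then

$$
\mathcal A=\mathcal S\otimes\widehat{SU}(N)_{k+N}\otimes\mathcal W_{N,k}\ \subset\ \mathcal F
\tag{3.3}
$$

is a unitary subalgebra containing the stress tensor. Its finite index follows from four known facts about conformal nets.

1. On the integer weight subspace $H^+$, the even part $\mathcal B(I)$ of $\mathcal M(I)$ is the local algebra of the net of $\widehat{SO}(n)_1$. Every unitary subalgebra defines a subnet whose vacuum subspace is the closure of that subalgebra. Affine and rank one lattice algebras give the usual loop group and lattice nets [18, §§7–8].

2. The nets of $\widehat{SU}(N)_k$ and of even lattices are completely rational [19], and so are their tensor products. A subnet containing the Virasoro net is irreducible, and an irreducible completely rational subnet has finite Jones index [20].

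3. In the local algebra of $\widehat{SU}(N)_k\otimes\widehat{SU}(N)_l$, the diagonal loop group algebra and its relative commutant generate a subfactor of finite index [8, Cor. 3.1]. The relative commutant maps the vacuum into the closure of the coset (1.1) [8, §2.1].

4. Suppose that a subnet has finite index in $\mathcal B$, and let $e_0$ be the projection onto its vacuum subspace. Then there are finitely many $m_j\in\mathcal B(I)$ with $\sum_jm_je_0m_j^*=1$ on $H^+$. They form a Pimsner–Popa basis [21].

The Sugawara tensor of $J^a$ is the stress tensor of $\mathcal F_{\rm ad}$. By facts 1 and 2, the net of $\mathcal S\otimes\widehat{SU}(N)_k\otimes\widehat{SU}(N)_N$ therefore has finite index in $\mathcal B$. By fact 3 with $l=N$, so does the subnet generated by $\mathcal S$, the diagonal currents and the relative commutant. Its vacuum subspace lies in the closure of $\mathcal A$. Extending $e_0$ by zero on the odd subspace, we get $e_0\le e$.

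To reach the odd subspace, let $\chi=\sqrt2\,\psi^1(f)$ with $f$ real, normalized and supported in $I$. This is an odd unitary in $\mathcal M(I)$. Apply fact 4 to the even parts of $\xi$ and of $\chi\xi$. The result is

$$
\|\xi\|^2=\sum_j\big(\|e_0m_j^*\xi\|^2+\|e_0m_j^*\chi\,\xi\|^2\big)\qquad(\xi\in H).
$$

Since $e_0\le e$, this proves (2.5).

**• Completeness and rationality**

*Proof of (b).* By the Proposition, $\mathcal A$ is $C_2$-cofinite. In a tensor product,

$$
(A\otimes A')_{(-2)}(B\otimes B')=\pm\sum_{i+j=-3}A_{(i)}B\otimes A'_{(j)}B' ,
$$

and each term has $i\le-2$ or $j\le-2$. Hence if $v\in\mathcal W_{N,k}$ is orthogonal to $C_2(\mathcal W_{N,k})$, then $\Omega\otimes\Omega\otimes v$ is orthogonal to $C_2(\mathcal A)$. The weights of such vectors are bounded, which gives $s_0$. Completeness follows from (a) and Section 2.2. ∎

*Proof of (c).* The inequality $e_0\le e$ still holds when $\mathcal W_{N,k}$ in (3.3) is replaced by its bosonic part. That part is therefore $C_2$-cofinite.

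For the coset (1.1), replace the adjoint fermions by $Nl$ complex fermions and include their algebra $\mathcal S$ as a further factor. Facts 1–4 and the argument above apply without change.

These algebras are simple and unitary. A simple unitary $C_2$-cofinite vertex operator algebra is rational [10, Thm. 1]. Its modules then form a modular tensor category [22]. ∎

**• A finite test for completeness**

*Proof of (d).* For $s\ge2$, let $\mathcal W^{(s)}$ be the subalgebra generated by the $O_w$ of spin at most $s$. It is unitary and contains the coset stress tensor $T$. Consider three conditions.

1. The OPEs of these $O_w$ close on their derivatives and normal ordered products.
2. A relation $P([T])=0$, with $P$ a nonzero polynomial, holds in the Zhu algebra [23] of the bosonic part of $\mathcal W^{(s)}$.
3. The spaces $\mathcal W^{(s)}$ and $\mathcal W_{N,k}$ have equal dimensions at every weight that is a root of $P$.

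Suppose that these hold. If the orthogonal complement of $\mathcal W^{(s)}$ in $\mathcal W_{N,k}$ were nonzero, its lowest weight space would be a module for the Zhu algebra, with $[T]$ acting as $L_0$. That weight would be a root of $P$, contradicting condition 3. Thus $\mathcal W^{(s)}=\mathcal W_{N,k}$, and the currents are complete by condition 1.

Conversely, all three conditions hold for $s\ge\max(2,s_0)$, because a $C_2$-cofinite algebra has a finite dimensional Zhu algebra.

Conditions 1 and 3 are finite linear algebra, which can be done over $\mathbb Q$ in a Chevalley basis. Condition 2 is witnessed by one finite identity among states. An enumeration of $s$ and of candidate identities therefore terminates. ∎

## 4 Conclusions and outlook

Every model in the unitary series $\mathcal W_{N,k}$ has a finite complete set of higher spin currents, given by (3.2), and its bosonic part is rational. All the diagonal cosets (1.1) are likewise finitely generated and rational. The Proposition applies to any other coset for which a finite index embedding of the form (3.3) can be found.

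The proof uses compactness and gives no numerical value for $s_0(N,k)$. In particular, it does not show that the sixteen currents of [1] are complete for $N=3$. If they are, the test in Section 3 can certify this at any given level. It also remains open whether the spins in a complete set can be bounded independently of $k$, and how they grow with $N$.

## Appendix A. The bound on the occupation numbers

This appendix proves Lemma 2. The method is to evolve $v$ along a holomorphic flow that dents the unit disc to a depth of order $\ell$, while rescaling $v$ only by a constant.

Put $\rho=1-\ell$ and

$$
g(z)=\frac{\ell^2}{1-\rho z^3},\qquad Z=T(g)=\ell^2\sum_{j\ge0}\rho^jL_{3j}.
$$

All operators below act on the finite dimensional space of weights at most $h$. Lemma 1 gives $Zv=\ell^2hv=v$.

On the unit circle, $\mathrm{Re}\,g=\frac{\ell^2}2(1+P)$, where $P=(1-\rho^2)/|1-\rho e^{3i\theta}|^2$ has mean $1$. We have $|(\sqrt{1+P})'|\le|(\sqrt P)'|\le3\sqrt P/\ell$. So $\phi=\sqrt{\mathrm{Re}\,g}$ satisfies $\|\phi'\|^2\le\frac92$. By (2.3), $\mathrm{Re}\langle\xi,Z\xi\rangle\ge-\frac{9n}8\|\xi\|^2$, and hence

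$$
\|e^{-tZ}\|\le e^{9nt/8}\qquad(t\ge0).
\tag{A.1}
$$

For a holomorphic germ $F=\sum_{j\ge0}F_jz^j$ at $0$, put $\psi^a[F]=\sum_jF_j\psi^a_{j+1/2}$. With $Y(z)=zg(z)$, equation (2.1) gives

$$
[Z,\psi^a[F]]=-\psi^a\big[YF'+\tfrac12Y'F\big].
$$

Let $\gamma_t$ be the flow of $\dot z=-Y(z)$. It fixes $0$, and it maps the closed disc into itself because $\mathrm{Re}\,g>0$ there.

The germ $F^t=(\gamma_t')^{1/2}F\circ\gamma_t$ obeys $\partial_tF^t=-Y(F^t)'-\frac12Y'F^t$. Therefore $e^{-tZ}\psi^a[F^t]e^{tZ}$ is independent of $t$, and

$$
\psi^a[F]\,v=e^t\,e^{-tZ}\,\psi^a[F^t]\,v .
\tag{A.2}
$$

On the closed disc $|Y'|\le4$, so $|\gamma_t'-1|\le e^{4t}-1<\frac12$ for $t\le\frac1{10}$. Take $t=\frac1{10}$ and define $d$ by $\gamma_t(1)=1-2d$. Since $Y(\gamma_s(1))=Y(1)\gamma_s'(1)$ and $Y(1)=\ell$, we get $\ell/40\le d\le3\ell/40$.

Put $z_0=1-d$. Integrating $\gamma_t'$ along the segment from $z$ to $1$ gives, for $|z|\le1$,

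$$
|z_0-\gamma_t(z)|\ge|1+d-z|-\tfrac12|1-z|\ge\tfrac12|1+d-z| .
$$

Now choose $F(z)=1/(z_0-z)$. Then $F^t$ is holomorphic on the closed disc, and its norm on the circle satisfies

$$
\|F^t\|^2\le\frac6{(1+d)^2-1}\le\frac{120}\ell .
$$

On the other hand, the vectors $\psi^a_rv$ have different weights, so

$$
\|\psi^a[F]v\|^2=\sum_{r>0}z_0^{-2r-1}\,n^a_r\ge\sum_{r>0}e^{\ell r/20}\,n^a_r .
$$

Combining these bounds with (A.1) and (A.2) gives (2.6), with $C=120\,n\,e^{(8+9n)/40}$. ∎

## Appendix B. Uniform approximation by polynomials

This appendix proves Lemma 4. Define

$$
\sigma(x)={\sum}'\langle\xi_S,U_\ell xU_\ell^*\,\xi_S\rangle .
$$

We will show that on $\mathcal M(I)$ this functional is given by a density matrix of uniformly bounded energy. The construction is the standard doubling of fermions.

Choose smooth real periodic functions $\phi,\tilde\phi$ with $\phi^2+\tilde\phi^2=1$, such that $\phi=1$ on $I$ and $\phi=0$ near $\pm\pi$. The map

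$$
\psi^a(f)\mapsto\psi^a(\phi f)\otimes1+(-1)^{2L_0}\otimes\psi^a(\tilde\phi f)
$$

preserves adjoints and anticommutators, so it defines a homomorphism of the fermion $C^*$-algebra. Compose it with $\sigma$ on the first factor and the vacuum state on the second. This gives a positive functional $\tau$ that equals $\sigma$ on $\mathcal P(I)$.

Split $\phi e_r$ into positive and negative modes. By (2.2) and (2.9), for $r>0$,

$$
\tau(\psi^a_{-r}\psi^a_r)\le2\sum_{s>0}\nu_s\,|\langle\phi D_\ell^{-1}e_s,e_r\rangle|^2+2\|(\phi e_r)_-\|^2+\|(\tilde\phi e_r)_-\|^2 .
$$

Multiply by $r$ and sum over $r>0$. The last two terms give constants, by (2.4). For the first term, use

$$
D_\ell^{-1}e_s=(\delta_\ell')^{1/2}e^{is\delta_\ell},\qquad \delta_\ell'(\theta)=\frac{\ell}{\cos^2\frac\theta2+\ell^2\sin^2\frac\theta2}.
$$

On the support of $\phi$, the function $(\delta'_\ell/\ell)^{1/2}$ and its derivative are bounded uniformly in $\ell$. The Cauchy–Schwarz inequality then gives

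$$
\sum_{r>0}r\,|\langle\phi D_\ell^{-1}e_s,e_r\rangle|^2\le\|\phi D_\ell^{-1}e_s\|\,\|(\phi D_\ell^{-1}e_s)'\|\le\text{const}\cdot\ell\,(1+\ell s).
$$

Hence

$$
\sum_{a,\,r>0}r\,\tau(\psi^a_{-r}\psi^a_r)\le B',
\tag{B.1}
$$

where $B'$ depends only on $B$ and $n$.

Restrict $\tau$ to the matrix algebra of modes with $|r|<m$. This gives a density matrix on $H$, with the higher modes empty, of trace at most $1$ and energy at most $B'$. Since $L_0$ has compact resolvent, these matrices have a limit point $\hat\tau$ in trace norm as $m\to\infty$. It represents $\tau$, and $\mathrm{Tr}\,\hat\tau L_0\le B'$. The normal functionals $\sigma$ and $\mathrm{Tr}(\hat\tau\,\cdot)$ agree on $\mathcal P(I)$, and therefore on $\mathcal M(I)$.

Let $P_E$ be the finite rank projection onto weights at most $E$. For $y\in\mathcal M(I)$ it follows that

$$
\sigma(y^*y)\le2\|yP_E\|^2+2\|y\|^2B'/E .
$$

Choose $E$ with $8\|b\|^2B'/E\le\varepsilon/2$. By Kaplansky's density theorem, there is a $b'\in\mathcal P(I)$ with $\|b'\|\le\|b\|$ and $2\|(b-b')P_E\|^2\le\varepsilon/2$. This choice depends on neither $\ell$ nor the vectors $\xi_S$. Taking $y=b-b'$ proves the lemma. ∎

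## References

[1] C. Ahn, *Higher spin currents in the $\mathcal N=1$ stringy coset minimal model*, arXiv:1211.2589.

[2] M. R. Gaberdiel and R. Gopakumar, Phys. Rev. D 83 (2011) 066007.

[3] C. Ahn, K. Schoutens and A. Sevrin, Int. J. Mod. Phys. A 6 (1991) 3467.

[4] C. Ahn, *Higher spin currents with arbitrary $N$ in the $\mathcal N=1$ stringy coset minimal model*, arXiv:1305.5892.

[5] T. Creutzig and A. R. Linshaw, *Cosets of affine vertex algebras inside larger structures*, arXiv:1407.8512.

[6] T. Arakawa, T. Creutzig and A. R. Linshaw, Invent. Math. 218 (2019) 145.

[7] T. Arakawa, Ann. Math. 182 (2015) 565.

[8] F. Xu, *Algebraic coset conformal field theories*, Commun. Math. Phys. 211 (2000) 1, arXiv:math/9810035.

[9] R. McRae, *On rationality for $C_2$-cofinite vertex operator algebras*, arXiv:2108.01898.

[10] C. Dong, L. Ren, F. Xu and Y. Zhu, *The equivalence of rationality and $C_2$-cofiniteness for unitary vertex operator algebras*, arXiv:2612.44915.

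[11] A. Riesen, *Associated varieties of finite-group orbifolds*, arXiv:2611.03611.

[12] C. Dong, X. Jiao and F. Xu, *On the Haagerup vertex operator algebras*, arXiv:2611.04778.

[13] Y.-P. Wang, Y.-t. Huang and S. Lee, *The landscape of rational conformal field theories II*, arXiv:2612.49655.

[14] P. Camassa, R. Longo, Y. Tanimoto and M. Weiner, Commun. Math. Phys. 309 (2012) 703; Y. Tanimoto, Ann. Henri Poincaré 12 (2011) 805.

[15] C. J. Fewster and S. Hollands, Rev. Math. Phys. 17 (2005) 577.

[16] M. R. Gaberdiel and A. Neitzke, Commun. Math. Phys. 238 (2003) 305; H. Li, Commun. Math. Phys. 259 (2005) 391.

[17] C. Procesi, Adv. Math. 19 (1976) 306.

[18] S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, Mem. Amer. Math. Soc. 254 (2018), no. 1213.

[19] F. Xu, Commun. Contemp. Math. 2 (2000) 307; C. Dong and F. Xu, Adv. Math. 206 (2006) 279.

[20] S. Carpi, Commun. Math. Phys. 244 (2004) 261, Prop. 3.7; Y. Kawahigashi and R. Longo, Ann. Math. 160 (2004) 493, Prop. 2.3.

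[21] M. Pimsner and S. Popa, Ann. Sci. École Norm. Sup. 19 (1986) 57; H. Kosaki, J. Funct. Anal. 66 (1986) 123.

[22] Y.-Z. Huang, Commun. Contemp. Math. 10 (2008) 871.

[23] Y. Zhu, J. Amer. Math. Soc. 9 (1996) 237.
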